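\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\AB}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EB}{\mathcal{E}}
\newcommand{\PB}{\mathcal{P}}
\newcommand{\SB}{\mathcal{S}}
\newcommand{\UB}{\mathcal{U}}
\newcommand{\VB}{\mathcal{V}}
\newcommand{\YB}{\mathcal{Y}}
\newcommand{\Ts}{\mathcal{T}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

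\title[Finitely or countably many unconditional bases]{Spaces with finitely or countably many unconditional bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a superreflexive Banach space that has exactly two normalized unconditional bases up to equivalence and permutation, and another one that has exactly $\aleph_0$. Thus the alternative ``one or uncountably many'' of [J. Hennefeld, \emph{On nonequivalent normalized unconditional bases for Banach spaces}, Proc. Amer. Math. Soc. \textbf{41} (1973), 156--158] fails once permutations are allowed. We also obtain, for every $n\ge2$ and $0<p<1$, a $p$-Banach space with exactly $n$ unconditional bases whose Banach envelope is $\ell_1$.
\end{abstract}

\maketitle

\section{Introduction}
\noindent When a space has more than one unconditional basis, the next thing to ask is how many it has. Given a quasi-Banach space $\XX$, let $\nu(\XX)$ be the number of its normalized unconditional bases, where two bases are identified if one is equivalent to a permutation of the other. We show that $\nu(\XX)$ can exceed one and still be finite or countable.

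\begin{theorem}[Main Theorem]\label{thm:main}\leavevmode
\begin{enumerate}
\item[(a)] There is a superreflexive Banach space with $\nu=2$.
\item[(b)] There is a superreflexive Banach space with $\nu=\aleph_0$.
\item[(c)] For every integer $n\ge 2$ and every $0<p<1$ there is a $p$-Banach space with $\nu=n$ which is isomorphic to its square and whose Banach envelope is $\ell_1$.
\end{enumerate}
\end{theorem}

Without permutations the count has been known for over fifty years. The spaces $c_0$, $\ell_1$ and $\ell_2$ have only one normalized unconditional basis up to equivalence, no other Banach space does \cite{LP,LZ}, and Hennefeld \cite{H} proved in 1973 that a Banach space with two such bases has uncountably many. Since the permutations of a single nonsymmetric basis already provide uncountably many, his theorem says little about the number of truly different unconditional structures. Classification up to permutation began with Edelstein and Wojtaszczyk \cite{EW} and was developed in the 1985 Memoir of Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT}. Many spaces with $\nu=1$ have been found since, among them Tsirelson's space \cite{CK}, direct sums of nonlocally convex spaces \cite{AA1,AA2} and, recently, Gowers' space and its convexifications \cite{AA4}. The counterpart of Hennefeld's theorem, namely whether $\nu(\XX)>1$ forces $\nu(\XX)$ to be uncountable or at least infinite, has to our knowledge remained open, even for quasi-Banach spaces. Theorem~\ref{thm:main} answers both forms of the question in the negative. For symmetric bases the analogue of part (a) is due to Read \cite{Read}.

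We follow the strategy that Albiac and Ansorena used in \cite{AA1} for finite sums of $\ell_p$ spaces. An arbitrary basis is split with the help of a weaker and better understood norm, and each piece is identified by cutting its vectors down to parts of their supports on which the coordinate functionals remain large. In the nonlocally convex summands of \cite{AA1} this always produces a subbasis of the canonical basis. We design spaces in which exactly one other outcome can occur. For (c) the weaker norm is that of the Banach envelope, as in \cite{AA1}. For (a) and (b) it is Hilbertian, and the space is built like Rosenthal's $X_{p,w}$ \cite{Ros}, with $\ell_p$ replaced by a space that is tight by support. Such spaces originate with Gowers \cite{Gow}, and we use an example of Ferenczi and Rosendal \cite{FR}. The idea that rigidity of Gowers' type constrains all the unconditional bases of a space appears in \cite{AA4}.

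\section{Preliminaries}
\noindent Scalars are real, finite direct sums carry the maximum quasi-norm, and $\XX\simeq\YY$ means that $\XX$ and $\YY$ are isomorphic. The symbols $\lesssim$ and $\approx$ denote one-sided and two-sided estimates whose constants do not depend on the coefficients involved. For Banach lattices we refer to \cite{LT}.

\subsection*{Sequence spaces and permutative equivalence}
A \emph{sequence space} over a countable set $I$ is a quasi-Banach lattice $\LL\subseteq\RR^I$ in which the unit vectors $(e_i)_{i\in I}$ form a normalized $1$-unconditional basis. For $A\subseteq I$ we write $\LL[A]$ for the closed span of $(e_i)_{i\in A}$. A functional $u^*\in\LL^*$ is identified with the function $u^*(i)=u^*(e_i)$.

Unconditional basic sequences are always semi-normalized, and they may be finite. We write $\BB\sim\BB'$ if $\BB$ is equivalent to a permutation of $\BB'$, and $\BB\preceq\BB'$ if $\BB$ is equivalent to a permutation of a subbasis of $\BB'$. The natural basis of the direct sum is denoted by $\BB\oplus\BB'$, and $\BB^s$ is the sum of $s$ copies of $\BB$. An unconditional basis that is partitioned into finitely many subbases is permutatively equivalent to their sum.

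\begin{theorem}\label{thm:SB}
Let $\BB$ and $\BB'$ be unconditional bases of quasi-Banach spaces.
\begin{enumerate}
\item[(i)] If $\BB\preceq\BB'$ and $\BB'\preceq\BB$, then $\BB\sim\BB'$ \textup{(\cite[Corollary 1]{Wojtowicz}, \cite[Proposition 2.11]{W2})}.
\item[(ii)] If $\BB^s\preceq(\BB')^s$ for some $s\in\NN$, then $\BB\preceq\BB'$ \textup{(\cite[Section 2]{AA2})}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:square}
Let $\BB$ be an infinite unconditional basis with $\BB^2\preceq\BB$. Then $\BB^s\sim\BB$ for all $s\in\NN$, and adding or deleting finitely many vectors yields a basis permutatively equivalent to $\BB$.
\end{lemma}

\begin{proof}
By induction, $\BB^s\preceq\BB$. If we delete $t$ vectors, one of $t+1$ disjoint copies of $\BB$ survives. If we add $t$ vectors, the new basis is equivalent to a subbasis of $\BB^2$. In each case Theorem~\ref{thm:SB}(i) applies.
\end{proof}

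We also need Wojtaszczyk's splitting theorem.

\begin{theorem}[{\cite[Theorem 2.1]{W1}; see also \cite[Theorem 3.5]{AA3}}]\label{thm:split}
Let $\XX$ and $\YY$ be Banach spaces such that all operators from $\XX$ to $\YY$ are compact. Then every unconditional basis of $\XX\oplus\YY$ can be partitioned into two subbases whose closed spans are isomorphic to $\XX$ and $\YY$, respectively.
\end{theorem}

\subsection*{Well complemented sequences and envelopes}
A disjointly supported semi-normalized sequence $(u_n)$ in a sequence space $\LL$ is \emph{well complemented} if there are $u_n^*\in\LL^*$ with $\supp u_n^*\subseteq\supp u_n$ and $u_n^*(u_n)=1$ such that $P(x)=\sum_n u_n^*(x)u_n$ defines a bounded operator on $\LL$. The sequence $(u_n^*)$ is then bounded.

If $\LL$ is continuously contained in $\ell_1$, then its Banach envelope is $\ell_1$, which is anti-Euclidean \cite[Proposition 2.10]{AA1}. Hence the reduction of Casazza and Kalton \cite{CK}, extended to quasi-Banach lattices in \cite{AKL}, takes the following form.

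\begin{theorem}[{\cite[Theorem 3.4]{AKL}; see the proof of \cite[Theorem 3.5]{AA1}}]\label{thm:AKL}
Let $\LL$ be a sequence space which is lattice $p$-convex for some $p>0$ and continuously contained in $\ell_1$. Then every unconditional basis of a complemented subspace of $\LL$ is permutatively equivalent to a well complemented sequence in $\LL^s$ for some $s\in\NN$.
\end{theorem}

\begin{lemma}[{cf.\ \cite[Lemma 3.1]{AA1}}]\label{lem:cut}
Let $(u_n)$ be well complemented, with functionals $(u_n^*)$. Suppose that $0\le v_n\le C|u_n|$ for all $n$, and that the numbers $\lambda_n=\sum_i v_n(i)|u_n^*(i)|$ are bounded away from zero. Then $(v_n)$ is equivalent to $(u_n)$.
\end{lemma}

\begin{proof}
Change the signs of the coordinates of $v_n$ to obtain $v_n'$ with $u_n^*(v_n')=\lambda_n$. Then $P(v_n')=\lambda_nu_n$, so
\[
\Big\|\sum a_nu_n\Big\|\lesssim\Big\|\sum a_nv_n'\Big\|=\Big\|\sum a_nv_n\Big\|\le C\Big\|\sum a_nu_n\Big\|.\qedhere
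\]
\end{proof}

\subsection*{Square functions and tightness}
Let $\LL$ be a Banach sequence space which is $2$-convex and has finite concavity, that is, it is $q$-concave for some $q<\infty$. Then $\LL$ is superreflexive and $\LL^*$ is $2$-concave. By Maurey's theorem \cite[Theorem 1.d.6]{LT}, $\LL$ has type $2$, and every unconditional basic sequence $(x_n)$ in $\LL$ or in $\LL^*$ satisfies
\begin{equation}\label{eq:Maurey}
\Big\|\sum a_nx_n\Big\|\approx\Big\|\Big(\sum|a_nx_n|^2\Big)^{1/2}\Big\|.
\end{equation}
A duality argument of the kind used in \cite{BCLT,CK} now gives a version of Lemma~\ref{lem:cut} for overlapping vectors.

\begin{lemma}\label{lem:cutbis}
Let $\LL$ be a $2$-convex Banach sequence space with finite concavity, and let $(u_n)_{n\in\NN}$ be an unconditional basis of $\LL$ with coordinate functionals $(u_n^*)$. Let $N\subseteq\NN$ and let $(A_n)_{n\in N}$ be pairwise disjoint finite sets with
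\[
\delta:=\inf_{n\in N}\sum_{i\in A_n}|u_n(i)u_n^*(i)|>0.
\]
Then $(\chi_{A_n}u_n)_{n\in N}$ is equivalent to $(u_n)_{n\in N}$.
\end{lemma}

\begin{proof}
Let $F\subseteq N$ be finite, $x=\sum_{n\in F}a_nu_n$ and $y=\sum_{n\in F}a_n\chi_{A_n}u_n$. Since $|y|\le(\sum_{n\in F}|a_nu_n|^2)^{1/2}$, \eqref{eq:Maurey} gives $\|y\|\lesssim\|x\|$.

Conversely, pick a norm-one functional $x^*$ with $x^*(x)=\|x\|$, and put $b_n=x^*(u_n)$ and $g=(\sum_{n\in F}|b_nu_n^*|^2)^{1/2}$. By \eqref{eq:Maurey} and unconditionality, $\|g\|_{\LL^*}\approx\|\sum_{n\in F}b_nu_n^*\|\lesssim1$. Therefore
\[
\delta\|x\|\le\sum_{n\in F}\sum_{i\in A_n}|a_nu_n(i)|\,|b_nu_n^*(i)|\le\sum_i|y(i)|\,g(i)\lesssim\|y\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Hilbert}
Let $(x_n)$ be an unconditional basic sequence in a Banach space of type $2$. If some operator $R$ from that space into a Hilbert space satisfies $\inf_n\|Rx_n\|>0$, then $(x_n)$ is equivalent to an orthonormal sequence.
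\end{lemma}

\begin{proof}
We have $\|\sum a_nx_n\|^2\approx\operatorname{Ave}_{\pm}\|\sum\pm a_nx_n\|^2$. Type $2$ bounds this average from above by a multiple of $\sum a_n^2$. The parallelogram law bounds it from below by $\|R\|^{-2}\sum a_n^2\|Rx_n\|^2$.
\end{proof}

\begin{proposition}\label{prop:G}
There is a Banach sequence space $\GG$ over $\NN$ which is $2$-convex with constant one, has finite concavity, and satisfies the following condition.
\begin{enumerate}
\item[(T)] For every $A\subseteq\NN$, no infinite block basic sequence in $\GG[A]$ is equivalent to a block basic sequence in $\GG[\NN\setminus A]$.
\end{enumerate}
In particular, no block basic sequence in $\GG$ is equivalent to the unit vector basis of $\ell_2$.
\end{proposition}

\begin{proof}
Building on \cite{ADKM}, Ferenczi and Rosendal \cite{FR} constructed a Banach space $X_u$ whose unconditional basis has two properties. It is \emph{tight by support}, so that no two disjointly supported infinite-dimensional block subspaces are isomorphic. It is also \emph{strongly asymptotically $\ell_1$}: there are $C$ and $f\colon\NN\to\NN$ such that any $n$ disjoint norm-one vectors supported in $[f(n),\infty)$ are $C$-equivalent to the unit vector basis of $\ell_1^n$.

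After a renorming, $X_u$ is a sequence space. Among any $n+f(n)$ disjoint vectors at least $n$ are supported in $[f(n),\infty)$. Thus $X_u$ does not contain the spaces $\ell_\infty^n$ uniformly on disjoint vectors, and so it has finite concavity \cite[Theorems 1.f.7 and 1.f.12]{LT}.

Let $\GG$ be the $2$-convexification of $X_u$. For disjoint vectors $(x_k)$ we have $\|\sum a_kx_k\|_\GG^2=\|\sum a_k^2x_k^2\|_{X_u}$, so $\GG$ inherits (T) from $X_u$. For the last assertion, compare the odd and the even terms of the sequence.
\end{proof}

\subsection*{Subbases of iterated sums}
Fix $0<q<r<1$. A \emph{word} is a finite, possibly empty, tuple $\alpha=(r_1,\dots,r_j)$ with entries in $\{q,r\}$. Its length is $|\alpha|=j$, and $\alpha'$ is $\alpha$ without its first letter. A \emph{subword} is obtained by deleting letters. Let $\UB_\alpha$ be the unit vector basis of $\ell_{r_1}(\ell_{r_2}(\cdots\ell_{r_j}))$, indexed by $\NN^j$, and let $\UB_\alpha^m$ be its subbasis indexed by $\{1,\dots,m\}^j$. For the empty word both consist of one vector. The \emph{sections} of a subbasis of $\UB_\alpha$ are obtained by fixing the first coordinate, and we regard them as subbases of $\UB_{\alpha'}$. We write $\AB\hookrightarrow\BB$ if $\AB\preceq\BB$ isometrically.

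Let $\alpha_j=(q,r,q,\dots)$ be the alternating word of length $j\ge1$. Let $\SB_j$ be the subbasis of $\UB_{\alpha_j}$ indexed by
\[
K_j=\{k\in\NN^j\colon k_i\le k_1\text{ for all }i\},
\]
and let $\Sp_j$ be its closed span. This sequence space is $q$-convex with constant one, and
\begin{equation}\label{eq:sandwich}
\|a\|_r\le\|a\|_{\Sp_j}\le\|a\|_q.
\end{equation}
Moving the sections far enough along the first coordinate shows that
\begin{equation}\label{eq:universal}
\AB\hookrightarrow\SB_j\text{ for every subbasis $\AB$ of $\UB_{\alpha_j}$ with finite sections.}
\end{equation}
In particular, $\UB^m_{\alpha_j}\hookrightarrow\SB_j\hookrightarrow\SB_{j+1}$ and $\SB_j^2\preceq\SB_j$.

\begin{proposition}\label{prop:chain}
Every infinite subbasis of $\SB_d$ is permutatively equivalent to $\SB_j$ for some $1\le j\le d$. Moreover, $\SB_j\preceq\SB_h$ only if $j\le h$.
\end{proposition}

The proof rests on two combinatorial lemmas.

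\begin{lemma}\label{lem:pieces}
Given a word $\alpha$ and $m\in\NN$, there is $C\in\NN$ such that every subbasis of $\UB_\alpha$ can be partitioned into at most $C$ pieces $\PB$, each of which satisfies $\UB_\beta^m\hookrightarrow\PB\hookrightarrow\UB_\beta$ for some subword $\beta$ of $\alpha$.
\end{lemma}

\begin{proof}
We use induction on $|\alpha|$, the empty word being trivial. Partition each section by the induction hypothesis and number its pieces. Label each piece with its number and its subword $\beta$ of $\alpha'$. The number of labels is bounded in terms of $\alpha$ and $m$. If a label occurs in at least $m$ sections, merge all the pieces that carry it; their union satisfies the conclusion with the subword $(r_1,\beta)$. Otherwise keep those pieces, which are fewer than $m$, as they are.
\end{proof}

\begin{lemma}\label{lem:length}
Let $\alpha$ and $\beta$ be words, and assume that consecutive letters of $\beta$ are distinct. If the bases $\UB_\beta^m$, $m\in\NN$, are uniformly permutatively equivalent to subbases of $\UB_\alpha$, then $|\beta|\le|\alpha|$.
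\end{lemma}

\begin{proof}
We use induction on $|\alpha|$. The cases in which $\alpha$ or $\beta$ is empty are clear. Put $\gamma=\beta'$ if $\alpha$ and $\beta$ have the same first letter, and $\gamma=\beta$ otherwise. It suffices to prove that $|\gamma|\le|\alpha'|$, and we may assume that $\gamma$ is nonempty. Its first letter differs from that of $\alpha$.

Consider the given embedding of $\UB^m_\gamma$ into $\UB_\alpha$. Choose a maximal family of vectors that lie in distinct sections of $\UB_\gamma^m$ and whose images lie in distinct sections of $\UB_\alpha$. If it has $t$ members, then the unit vector bases of $\ell_q^t$ and $\ell_r^t$ are equivalent with a constant independent of $m$. So $t\le t_0$ for some $t_0$ independent of $m$.

By maximality, the remaining $m-t$ sections of $\UB^m_\gamma$ are mapped into $t$ sections of $\UB_\alpha$. This colours a copy of $\UB_\gamma^{m-t_0}$ with at most $t_0$ colours. Applying the pigeonhole principle at each level, from the last coordinate to the first, we find a monochromatic isometric copy of $\UB_\gamma^{m'}$ with $m'\ge(m-t_0)/t_0$. It is mapped into a single section, that is, into $\UB_{\alpha'}$. Since $m$ is arbitrary, the induction hypothesis gives $|\gamma|\le|\alpha'|$.
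\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
The second assertion follows from Lemma~\ref{lem:length}. Let $\AB$ be an infinite subbasis of $\SB_d$. It meets infinitely many sections, so there is a largest $j\in\{1,\dots,d\}$ such that $\UB^m_{\alpha_j}\hookrightarrow\AB$ for all $m$.

As $\UB_{\alpha_j}^{tm}$ contains $t$ disjoint copies of $\UB^m_{\alpha_j}$, a copy of $\UB^m_{\alpha_j}$ can be found in $\AB$ outside any given finite set. So we can place such copies, for $m=1,2,\dots$, in disjoint groups of sections. They span an $\ell_q$-sum, whence $\SB_j\preceq\AB$.

By Theorem~\ref{thm:SB}(i), it remains to prove that $\AB\preceq\SB_j$, and we may assume that $j<d$. Pick $m$ such that $\UB^m_{\alpha_{j+1}}\not\hookrightarrow\AB$. Apply Lemma~\ref{lem:pieces} to each section of $\AB$, and label each piece with its number and its word. There are finitely many labels. Let $\PB$ be the union of the pieces with a given label, and let $\beta$ be the corresponding word.

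If $\PB$ is finite, then $\PB\preceq\SB_j$. Otherwise the label occurs in infinitely many sections. Then $\UB^m_{(q,\beta)}\hookrightarrow\PB$, and $\PB$ is isometrically a subbasis of $\UB_{(q,\beta)}$ with finite sections. Merging equal consecutive letters turns $(q,\beta)$ into some $\alpha_h$ and identifies $\UB_{(q,\beta)}$ with $\UB_{\alpha_h}$. The sections of $\PB$ remain finite, so $\PB\hookrightarrow\SB_h$ by \eqref{eq:universal}. Since $\UB^m_{\alpha_h}\hookrightarrow\UB^m_{(q,\beta)}\hookrightarrow\AB$, we have $h\le j$. Thus $\PB\preceq\SB_j$ for every label, and $\AB\preceq\SB_j^s\sim\SB_j$ for some $s$.
\end{proof}

\section{Unconditional bases in an intersection of Banach sequence spaces}\label{sec:X}
\noindent The goal of this section is Theorem~\ref{thm:X}, which lists all the unconditional bases of the intersection of $\GG$ with a suitable weighted Hilbert space.

Let $\GG$ be as in Proposition~\ref{prop:G}. By $2$-convexity, $\|x\|_\GG\le\|x\|_2$. For a finite interval $J\subseteq\NN$ put
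\[
\lambda(J)=\max\{\|x\|_2^2\colon \supp x\subseteq J,\ \|x\|_\GG=1\}.
\]
No tail of the basis of $\GG$ is equivalent to the unit vector basis of $\ell_2$. Hence we can partition $\NN$ into finite intervals $J_1<J_2<\cdots$ with $\lambda(J_k)\ge k$. Set $w_i=1/\lambda(J_k)$ for $i\in J_k$, so that $0<w_i\le1$ and $w_i\to0$. We define $\XX=\GG\cap\ell_2(w)$, with the norm
\[
\|x\|=\max\{\|x\|_\GG,\|x\|_w\},\qquad \|x\|_w=\Big(\sum_i w_i\,x(i)^2\Big)^{1/2}.
\]
This is a $2$-convex Banach sequence space with finite concavity, so it is superreflexive and has type $2$.

\begin{lemma}\label{lem:absorb}
The space $\XX$ is isomorphic to $\XX\oplus\ell_2$, to $\XX\oplus\RR^m$ for all $m\in\NN$, and to all its closed subspaces of finite codimension.
\end{lemma}

\begin{proof}
Let $y_k$ attain the maximum that defines $\lambda(J_k)$. Then $\|y_k\|_\GG=\|y_k\|_w=1$ and, by $2$-convexity,
\[
\Big\|\sum a_ky_k\Big\|_\GG\le\Big(\sum a_k^2\Big)^{1/2}=\Big\|\sum a_ky_k\Big\|_w.
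\]
So $(y_k)$ spans a copy of $\ell_2$ in $\XX$, and the orthogonal projection of $\ell_2(w)$ onto that copy is a contraction on $\XX$. Thus $\XX\simeq\XX_0\oplus\ell_2$ for some $\XX_0$. The lemma follows, because closed subspaces of the same finite codimension are isomorphic.
\end{proof}

We call an infinite semi-normalized sequence $(x_k)$ in $\XX$ \emph{thin} if $\|x_k\|_w\to0$. Every infinite subbasis of $(e_i)$ is thin. The next lemma shows that thin sequences retain the rigidity of $\GG$.

\begin{lemma}\label{lem:thin}
Let $A\subseteq\NN$. A thin sequence in $\XX[A]$ is not equivalent to any sequence in $\XX[\NN\setminus A]\oplus\ell_2$.
\end{lemma}

\begin{proof}
Let $(x_k)$ be thin in $\XX[A]$. It tends to zero coordinatewise. By a gliding hump argument, a subsequence is equivalent to a thin block basic sequence $(x_k')$ in $\XX[A]$. We may also arrange that $\sum_k\|x_k'\|_w\le\inf_k\|x_k'\|_\GG$. Then
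\[
\Big\|\sum a_kx_k'\Big\|_w\le\max_k|a_k|\,\inf_k\|x_k'\|_\GG\le\Big\|\sum a_kx_k'\Big\|_\GG.
\]
Thus every thin sequence in $\XX[A]$ has a subsequence equivalent to a block basic sequence in $\GG[A]$.

Suppose now that $(x_k)$ is equivalent to a sequence $((z_k,h_k))_k$ in $\XX[\NN\setminus A]\oplus\ell_2$. Passing to a subsequence, we assume that both are equivalent to a block basic sequence in $\GG[A]$. Then they are unconditional, and none of their subsequences is equivalent to the unit vector basis of $\ell_2$. Lemma~\ref{lem:Hilbert}, applied to the inclusion of $\XX\oplus\ell_2$ into the Hilbertian sum of $\ell_2(w)$ and $\ell_2$, forces $\|z_k\|_w\to0$ and $\|h_k\|_2\to0$.

By the principle of small perturbations we may assume, after passing to a further subsequence, that $(z_k)$ is thin and equivalent to $(x_k)$. By the first paragraph, a subsequence of $(z_k)$ is equivalent to a block basic sequence in $\GG[\NN\setminus A]$. This contradicts (T).
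\end{proof}

It follows that each vector of an unconditional basis of $\XX$ is either large in $\ell_2(w)$ or shares a large coordinate with its coordinate functional.

\begin{lemma}\label{lem:dichotomy}
Let $(u_n)_{n\in\NN}$ be a normalized unconditional basis of $\XX$ with coordinate functionals $(u_n^*)$, and put $\mu_n(i)=|u_n(i)u_n^*(i)|$. There is $\delta>0$ such that for every $n$ either $\|u_n\|_w\ge\delta$ or $\max_i\mu_n(i)\ge\delta$.
\end{lemma}

\begin{proof}
We regard $\mu_n$ as a finite measure on $\NN$. Its mass is at least $u_n^*(u_n)=1$. If the lemma fails, then $\|u_n\|_w\to0$ and $c_n:=\max_i\mu_n(i)\to0$ along an infinite set $N\subseteq\NN$.

Given $m$, take $n\in N$ so large that $(m+1)c_n<1/4$. Let $m'$ be the least integer with $\mu_n((m,m'])\ge1/4$. Then $\mu_n([1,m'])<1/2$, so $\mu_n((m',m''])\ge1/4$ for some $m''$. Iterating, we get $n_1<n_2<\cdots$ in $N$ and finite intervals $A_1<B_1<A_2<B_2<\cdots$ with
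\[
\mu_{n_k}(A_k)\ge1/4,\qquad\mu_{n_k}(B_k)\ge1/4.
\]
By Lemma~\ref{lem:cutbis}, both $(\chi_{A_k}u_{n_k})$ and $(\chi_{B_k}u_{n_k})$ are equivalent to $(u_{n_k})$. In particular the first sequence is semi-normalized, and hence thin. This contradicts Lemma~\ref{lem:thin} with $A=\bigcup_kA_k$.
\end{proof}

For $m\in\ZZ\cup\{\infty\}$ we define a subbasis $\EB_m$ of the unit vector basis of $\XX\oplus\ell_2$. If $m\le0$, it is the subbasis $(e_i)_{i>-m}$ of $\XX$. If $1\le m\le\infty$, it consists of $\EB_0$ and the first $m$ unit vectors of $\ell_2$.

\begin{theorem}\label{thm:X}
Every unconditional basis of $\XX$ is permutatively equivalent to $\EB_m$ for exactly one $m\in\ZZ\cup\{\infty\}$.
\end{theorem}

\begin{proof}
Let $(u_n)$, $(\mu_n)$ and $\delta$ be as in Lemma~\ref{lem:dichotomy}. Put
\[
N_2=\{n\colon\|u_n\|_w\ge\delta\},\qquad N_1=\NN\setminus N_2.
\]
By Lemma~\ref{lem:Hilbert}, $(u_n)_{n\in N_2}$ is equivalent to an orthonormal system. For $n\in N_1$ choose $\pi(n)\in\NN$ with $\mu_n(\pi(n))\ge\delta$. With $C=\sup_n\|u_n^*\|$ we have
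\begin{equation}\label{eq:coef}
\delta/C\le|u_n(\pi(n))|\le1,\qquad n\in N_1.
\end{equation}
Hence, by Lemma~\ref{lem:cutbis}, for every set $N\subseteq N_1$ on which $\pi$ is one-to-one,
\begin{equation}\label{eq:match}
(u_n)_{n\in N}\text{ is equivalent to }(e_{\pi(n)})_{n\in N}.
\end{equation}
Since $e_i=\sum_nu_n^*(i)u_n$ unconditionally, $\sum_n\mu_n(i)<\infty$ for each $i$. So the fibres of $\pi$ are finite.

We claim that only finitely many fibres have more than one point. Otherwise there are $i_1<i_2<\cdots$ and $n_k\ne m_k$ with $\pi(n_k)=\pi(m_k)=i_k$. Put
\[
z_k=u_{m_k}(i_k)\,u_{n_k}-u_{n_k}(i_k)\,u_{m_k},
\]
so that $z_k(i_k)=0$. By unconditionality, \eqref{eq:coef} and \eqref{eq:match},
\[
\Big\|\sum a_kz_k\Big\|\approx\Big\|\sum a_ku_{n_k}\Big\|+\Big\|\sum a_ku_{m_k}\Big\|\approx\Big\|\sum a_ke_{i_k}\Big\|.
\]
The sequence $(z_k)$ is weakly null because $\XX$ is reflexive, and each $z_k$ belongs to $c_0$. Given $\varepsilon>0$, we can therefore pass to a subsequence with $|z_k(i_j)|\le\varepsilon2^{-j-k}$ for all $j\ne k$. Let $A$ be the set of the remaining indices $i_k$. Then $\sum_k\|\chi_Az_k\|\le\varepsilon$. For small $\varepsilon$, the sequence $(\chi_{\NN\setminus A}z_k)$ is equivalent to $(z_k)$, and hence to the thin sequence $(e_i)_{i\in A}$. This contradicts Lemma~\ref{lem:thin} and proves the claim.

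After moving finitely many indices from $N_1$ to $N_2$, the map $\pi$ is one-to-one on $N_1$, and $(u_n)_{n\in N_2}$ is still equivalent to an orthonormal system. Let $D=\NN\setminus\pi(N_1)$. By \eqref{eq:match}, $(u_n)$ is permutatively equivalent to the unit vector basis of $\XX[\NN\setminus D]\oplus\ell_2(N_2)$. In particular $\XX$ embeds into $\XX[\NN\setminus D]\oplus\ell_2$. If $D$ were infinite, the image of $(e_i)_{i\in D}$ would contradict Lemma~\ref{lem:thin}. So $D$ is finite.

Put $m=|N_2|-|D|$. For large $t$, both $(u_n)$ and $\EB_m$ are permutatively equivalent to the sum of $(e_i)_{i>t}$ and an orthonormal system with $t+m$ elements. Thus $(u_n)\sim\EB_m$.

Finally, let $\sigma$ be a bijection of index sets that witnesses $\EB_m\sim\EB_{m'}$. Suppose that $\sigma$ moves infinitely many of the indices $i\in\NN$ of the unit vectors of $\XX$. Then we can recursively choose an infinite set $A$ of such indices with $\sigma(A)\cap A=\emptyset$. This makes $(e_i)_{i\in A}$ equivalent to a sequence in $\XX[\NN\setminus A]\oplus\ell_2$, against Lemma~\ref{lem:thin}. Hence, for some large $t$, $\sigma$ fixes every $i>t$. It then maps the other $t+m$ indices of $\EB_m$ onto the other $t+m'$ indices of $\EB_{m'}$, and so $m=m'$.
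\end{proof}

\section{Complemented sequences in a sum of quasi-Banach lattices}\label{sec:V}
\noindent We now place a complemented copy of $\Sp_d$ inside a space whose basis has no infinite subbasis in common with $\SB_d$. Theorem~\ref{thm:V} shows that this creates no other complemented unconditional basic sequences. Flat blocks play the role of the vectors $y_k$ of Section~\ref{sec:X}; their complementation in nonlocally convex Orlicz spaces was studied by Kalton \cite{K}.

Fix $d\in\NN$ and $0<p<q<r<1$. Write $\Sp=\Sp_d$, $\SB=\SB_d$ and $K=K_d$. For $k\in K$ put
\[
M_k=2^{k_1},\qquad I_k=\{k\}\times\{1,\dots,M_k\},
\]
and let $I=\bigcup_{k\in K}I_k$. Let $\WW$ be the lattice of all $g\in\RR^I$ for which
\[
\|g\|_\WW=\big\|(M_k\|\chi_{I_k}g\|_\infty)_{k\in K}\big\|_\Sp
\]
is finite. It is $p$-convex with constant one. We define $\VV=\ell_p(I)+\WW$, with the $p$-norm
\[
\|x\|=\inf\big\{(\|f\|_p^p+\|g\|_\WW^p)^{1/p}\colon x=f+g\big\}.
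\]
The infimum does not change if $f$ and $g$ are required to vanish outside $\supp x$.

Put $\Sigma(x)=(\|\chi_{I_k}x\|_1)_{k\in K}$. We have $\|\Sigma(g)\|_\Sp\le\|g\|_\WW$ and, by \eqref{eq:sandwich}, $\|\Sigma(f)\|_\Sp\le\|f\|_p$. Since $\Sp$ is $p$-normed,
\begin{equation}\label{eq:V}
\|x\|_1\le\|\Sigma(x)\|_\Sp\le\|x\|\le\min\{\|x\|_p,\|x\|_\WW\}.
\end{equation}
Finitely supported vectors are dense in both summands, so $\VV$ is a sequence space. We denote its unit vector basis by $\VB$, and the subbasis indexed by $A\subseteq I$ by $\VB[A]$.

Given $0<\eta\le1$, an \emph{$\eta$-plateau over $k$} is a vector $M_k^{-1}\chi_D$ with $D\subseteq I_k$ and $|D|\ge\eta M_k$. If $v_k$ is an $\eta$-plateau over $k$ for each $k$ in a subset of $K$, then \eqref{eq:V} gives
\begin{equation}\label{eq:plateau}
\eta\|a\|_\Sp\le\Big\|\sum a_kv_k\Big\|\le\|a\|_\Sp
\end{equation}
for all finitely supported $a$ on that subset.

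\begin{lemma}\label{lem:V}\leavevmode
\begin{enumerate}
\item[(i)] $\VV$ is lattice $p$-convex, and its Banach envelope is $\ell_1$.
\item[(ii)] $\VB^2\sim\VB$.
\item[(iii)] $\VV\simeq\VV\oplus\Sp_j$ for $1\le j\le d$.
\item[(iv)] No infinite basis $\BB$ satisfies both $\BB\preceq\VB$ and $\BB\preceq\SB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x_n=f_n+g_n$ for $n$ in a finite set, and put $f=(\sum|f_n|^p)^{1/p}$ and $g=(\sum|g_n|^p)^{1/p}$. Then $(\sum|x_n|^p)^{1/p}\le2^{1/p}(f+g)$ and
\[
\|f+g\|^p\le\|f\|_p^p+\|g\|_\WW^p\le\sum_n\big(\|f_n\|_p^p+\|g_n\|_\WW^p\big).
\]
This proves $p$-convexity. The envelope is $\ell_1$ by \eqref{eq:V} and \cite[Proposition 2.10]{AA1}.

(ii) The map $\tau(k)=(k_1+1,k_2,\dots,k_d)$ induces an isometry of $\Sp$ into itself, and $M_{\tau(k)}=2M_k$. The injections $(k,t)\mapsto(\tau(k),t)$ and $(k,t)\mapsto(\tau(k),M_k+t)$ of $I$ into $I$ have disjoint ranges. Each of them preserves $\|\cdot\|_p$ and doubles $\|\cdot\|_\WW$, so it induces an isomorphic embedding of $\VV$. Thus $\VB^2\preceq\VB$, and Lemma~\ref{lem:square} applies.

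(iii) By \eqref{eq:plateau}, $a\mapsto\sum a_kM_k^{-1}\chi_{I_k}$ embeds $\Sp$ into $\VV$. By \eqref{eq:V}, its left inverse $x\mapsto(\sum_{i\in I_k}x(i))_k$ is bounded. So $\Sp$ is complemented in $\VV$. Moreover $\Sp\oplus\Sp_j\simeq\Sp$, because $\SB\preceq\SB\oplus\SB_j\preceq\SB^2\preceq\SB$.

(iv) Every infinite subset of $I$ contains a sequence of points $i_n\in I_{k(n)}$ with $\sum_nM_{k(n)}^{-p}\le1$. If $g$ is supported on these points, then $|g(i_n)|\le\|g\|_\WW/M_{k(n)}$, so $\|g\|_p\le\|g\|_\WW$. Hence $(e_{i_n})$ is isometrically equivalent to the unit vector basis of $\ell_p$. By \eqref{eq:sandwich}, no subbasis of $\SB$ is equivalent to that basis.
\end{proof}

Next we describe the vectors whose quasi-norm is comparable to their norm in the envelope.

\begin{lemma}\label{lem:shape}
For every $0<c\le1$ there is $0<\eta\le1$ with the following properties.
\begin{enumerate}
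\item[(i)] If $\|h\|_\Sp\le1$ and $\|h\|_1\ge c$, then $|h|\ge\eta e_k$ for some $k\in K$.
\item[(ii)] If $h\in\VV$, $\|h\|\le1$ and $\|h\|_1\ge c$, then $|h|\ge\eta v$, where $v$ is either some $e_i$ or an $\eta$-plateau.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=(c/8)^{1/(1-r)}$ and $\eta=\gamma/8$. Since $\|a\|_1\le\|a\|_\infty^{1-r}\|a\|_r^r$,
\begin{equation}\label{eq:peak}
\|a\|_r\le4\ \text{ and }\ \|a\|_1\ge c/2\quad\text{imply}\quad\|a\|_\infty\ge\gamma.
\end{equation}
Together with \eqref{eq:sandwich}, this proves (i).

For (ii), write $h=f_0+g_0$ with $\|f_0\|_p\le2$ and $\|g_0\|_\WW\le2$. Let $f$ be the restriction of $h$ to the set where $|f_0|\ge|g_0|$, and let $g=h-f$. Then $|f|+|g|=|h|$, $\|f\|_p\le4$ and $\|g\|_\WW\le4$. If $\|f\|_1\ge c/2$, then $\|h\|_\infty\ge\gamma$ by \eqref{eq:peak}.

Otherwise $\|\Sigma(g)\|_1\ge c/2$ and $\|\Sigma(g)\|_r\le4$. By \eqref{eq:peak} there is $k$ with $\|\chi_{I_k}g\|_1\ge\gamma$. Let $D=\{i\in I_k\colon|g(i)|\ge\gamma/(2M_k)\}$. Since $|g|\le4/M_k$ on $I_k$,
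\[
\gamma\le\frac{\gamma}{2}+\frac{4|D|}{M_k}.
\]
So $v=M_k^{-1}\chi_D$ is an $\eta$-plateau, and $|h|\ge\eta v$.
\end{proof}

\begin{theorem}\label{thm:V}
Let $A\subseteq I$, and let $\BB$ be an unconditional basis of a complemented subspace of $\VV[A]\oplus\Sp$. Then $\BB\preceq\VB[A]^s\oplus\SB$ for some $s\in\NN$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:AKL} we may assume that $\BB=(u_n)$ is a well complemented sequence in $\VV[A]^s\oplus\Sp^s$, with functionals $(u_n^*)$. Let $C\ge1$ be a common bound for $\|u_n\|$, $\|u_n\|_1$ and $\|u_n^*\|_\infty$. Let $h_n$ be the restriction of $|u_n|$ to the set where $|u_n^*|\ge1/(2C)$. Then
\[
1=u_n^*(u_n)\le\frac12+C\|h_n\|_1.
\]
So one of the $2s$ components of $h_n/C$ has $\ell_1$-norm at least $c=1/(4sC^2)$, while its quasi-norm is at most one.

Let $\eta$ be given by Lemma~\ref{lem:shape}. For each $n$ we obtain a vector $v_n$ with $0\le\eta v_n\le h_n$ which is either a member of $\VB[A]^s\oplus\SB^s$ or an $\eta$-plateau in one of the copies of $\VV[A]$. In both cases
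\[
\sum_iv_n(i)|u_n^*(i)|\ge\frac{\|v_n\|_1}{2C}\ge\frac{\eta}{2C}.
\]
By Lemma~\ref{lem:cut}, $\BB$ is equivalent to the disjointly supported sequence $(v_n)$.

The vectors $v_n$ of the first kind form a subbasis of $\VB[A]^s\oplus\SB^s$. As for the plateaux, each copy of each set $I_k$ supports at most $1/\eta$ of them. So they split into finitely many families, each consisting of plateaux over distinct indices $k$ in a single copy of $\VV[A]$. By \eqref{eq:plateau}, each family is equivalent to a subbasis of $\SB$. Therefore $\BB\preceq\VB[A]^s\oplus\SB^t$ for some $t$, and $\SB^t\sim\SB$ by Lemma~\ref{lem:square}.
\end{proof}

\section{Proof of the Main Theorem}
\noindent It remains to count. We begin with part (b), on which part (a) depends.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\XX$ be the superreflexive space of Section~\ref{sec:X}. By Lemma~\ref{lem:absorb}, each $\EB_m$ spans a space isomorphic to $\XX$, so it is equivalent to a basis of $\XX$. By Theorem~\ref{thm:X}, the classes of unconditional bases of $\XX$ are then in one-to-one correspondence with $\ZZ\cup\{\infty\}$.
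\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We add to $\XX$ a summand that makes the finite values of $m$ indistinguishable. Let $\YY$ be a Banach space with an unconditional basis $\YB$ such that
\begin{enumerate}
\item[(1)] $\nu(\YY)=1$;
\item[(2)] adding one vector to $\YB$ gives a basis permutatively equivalent to $\YB$; and
\item[(3)] $\YY$ has cotype $2$ and contains no copy of $\ell_2$.
\end{enumerate}
For instance, $\ell_1$ is such a space. We claim that $\nu(\XX\oplus\YY)=2$.

Suppose that an operator $T\colon\XX\to\YY$ is not compact. As $\XX$ is reflexive, there is a normalized weakly null sequence $(x_k)$ with $\inf_k\|Tx_k\|>0$. Passing to a subsequence, both $(x_k)$ and $(Tx_k)$ are unconditional basic sequences. Since $\YY$ has cotype $2$ and $\XX$ has type $2$,
\[
\|a\|_2\lesssim\Big\|\sum a_kTx_k\Big\|\lesssim\Big\|\sum a_kx_k\Big\|\lesssim\|a\|_2,
\]
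which contradicts (3).

So Theorem~\ref{thm:split} applies. By (1) and Theorem~\ref{thm:X}, every unconditional basis of $\XX\oplus\YY$ is permutatively equivalent to $\EB_m\oplus\YB$ for some $m\in\ZZ\cup\{\infty\}$. By Lemma~\ref{lem:absorb}, all these bases occur. By (2), $\EB_m\oplus\YB\sim\EB_{m+1}\oplus\YB$ for every $m\in\ZZ$. This leaves
\[
\EB_0\oplus\YB\qquad\text{and}\qquad\EB_\infty\oplus\YB.
\]
The second basis has a subbasis equivalent to the unit vector basis of $\ell_2$. The first does not, by Lemma~\ref{lem:thin} and (3). The claim is proved.

To obtain a superreflexive example, let $\YY$ be the dual of the $2$-convexified Tsirelson space $\Ts^{(2)}$. The space $\Ts^{(2)}$ is superreflexive and $2$-convex, contains no copy of $\ell_2$, and its basis $(t_n)_{n\ge1}$ is equivalent to $(t_{n+1})_{n\ge1}$ \cite{CS}. Also, $\nu(\Ts^{(2)})=1$ \cite{BCLT}. By duality, $\YY$ is superreflexive, has cotype $2$, and satisfies (1) and (2).

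If $\YY$ contained $\ell_2$, some normalized block basic sequence $(f_k)$ in $\YY$ would be equivalent to the unit vector basis of $\ell_2$. Choose normalized $x_k\in\Ts^{(2)}$ with $\supp x_k\subseteq\supp f_k$ and $f_k(x_k)=1$. Then $(x_k)$ would satisfy a lower $\ell_2$-estimate by duality and an upper one by $2$-convexity, which is impossible. So (3) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $\VV$ be the space of Section~\ref{sec:V} with $d=n-1$, and let $\SB_0$ be the empty basis. By Lemma~\ref{lem:V}, $\VV\simeq\VV^2$, the Banach envelope of $\VV$ is $\ell_1$, and each of the $n$ bases
\begin{equation}\label{eq:list}
\VB\oplus\SB_j,\qquad 0\le j\le d,
\end{equation}
is equivalent to a basis of $\VV$.

Suppose that $\VB\oplus\SB_j\sim\VB\oplus\SB_h$ with $j>h$. By Lemma~\ref{lem:V}(iv), only finitely many vectors of $\SB_j$ are matched with vectors of $\VB$. So $h\ge1$ and, by Lemma~\ref{lem:square}, $\SB_j\preceq\SB_h$. This contradicts Proposition~\ref{prop:chain}. Hence the bases \eqref{eq:list} lie in distinct classes.

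Now let $\BB$ be any unconditional basis of $\VV$. Theorem~\ref{thm:V} and Lemma~\ref{lem:V}(ii) give $\BB\preceq\VB\oplus\SB$. That is,
\[
\BB\sim\VB[A]\oplus\AB
\]
for some $A\subseteq I$ and some subbasis $\AB$ of $\SB$. In particular, $\VV$ is isomorphic to a complemented subspace of $\VV[A]\oplus\Sp$. A second application of Theorem~\ref{thm:V} yields $\VB\preceq\VB[A]^s\oplus\SB$ for some $s$.

By Lemma~\ref{lem:V}(iv), only finitely many vectors of $\VB$ are sent into $\SB$. Lemma~\ref{lem:square} then gives $\VB^s\sim\VB\preceq\VB[A]^s$. By both parts of Theorem~\ref{thm:SB}, $\VB[A]\sim\VB$, and so $\BB\sim\VB\oplus\AB$. If $\AB$ is finite, then $\BB\sim\VB$ by Lemma~\ref{lem:square}. Otherwise $\AB\sim\SB_j$ for some $1\le j\le d$, by Proposition~\ref{prop:chain}. In either case $\BB$ is permutatively equivalent to one of the bases \eqref{eq:list}. Thus $\nu(\VV)=n$.
\end{proof}

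\begin{remark}
The spaces in Theorem~\ref{thm:main}(c) are not locally convex, and the condition $r<1$ is essential in Lemma~\ref{lem:shape}. We have not determined which integers $n\ge3$ are values of $\nu$ on Banach spaces.
\end{remark}

\end{document}
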